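\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{maintheorem}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\KM}{\mathrm{K}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cI}{\mathcal{I}}

\title[Cyclic covers of products]{Stable irrationality of cyclic covers of products}
\author{Claude}
\date{Autonomous unpublished manuscript}

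\begin{document}

\begin{abstract}
We show that a very general cyclic cover of degree $m$ of $(\PP^N)^r$, with $r\geq 3$ and with ample branch divisor, has torsion order divisible by $m$. It is therefore neither stably nor retract rational. No lower bound on the degree of the branch divisor is needed, and the factors can be replaced by arbitrary smooth projective varieties. The proof specializes zero-cycles to an explicit affine hypersurface carrying a symbol that vanishes at infinity.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an uncountable algebraically closed field, and let $m\geq 2$ be an integer that is invertible in $k$. If $L$ is a very ample line bundle on a smooth projective $k$-variety $Y$, then each section $F$ of $L^{m}$ defines a cyclic cover $w^m=F$ of $Y$. When $Y$ is a projective space or a product of projective spaces, these covers are among the simplest Fano varieties after hypersurfaces. The rationality problem asks for which $Y$, $L$ and $m$ the very general cover is rational, stably rational or retract rational.

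Koll\'ar proved irrationality of covers of products of two projective spaces by reduction to positive characteristic \cite{Kol}. After the work of Voisin \cite{Voi} and of Colliot-Th\'el\`ene and Pirutka \cite{CTP1}, stable irrationality of covers of a projective space was established in \cite{CTP2,Oka}. These results need a branch divisor whose degree grows linearly with the dimension. For covers of a projective space, Schreieder reduced this to logarithmic growth \cite{Sch1,Sch2}. Double covers of $(\PP^1)^3$ are treated in the work on conic bundles and Fano threefolds in \cite{HKT,HT}.

For hypersurfaces, bounds independent of the dimension were found only recently, by Hotchkiss in degree at least five \cite{Hot} and by B\"ohning, Graf von Bothmer, Pirutka and Zhang in degree four \cite{BBPZ}. Liang and Xu obtained results of this kind for complete intersections in products of projective spaces \cite{LX}.

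\medskip

In this paper we solve the problem for covers of products of at least three factors of the same dimension. The answer is stated in terms of the torsion order, whose definition is recalled in Section \ref{ss:tor}.

\begin{maintheorem}
Let $r\geq 3$. Let $Y_1,\ldots,Y_r$ be smooth projective $k$-varieties of the same dimension $N\geq 1$, and let $H_i$ be a very ample line bundle on $Y_i$. Then the torsion order of a very general $m$-fold cyclic cover of $(Y_1\times\cdots\times Y_r,\,H_1\boxtimes\cdots\boxtimes H_r)$ is divisible by $m$.
\end{maintheorem}

Such a cover has no decomposition of the diagonal, it is neither stably rational nor retract rational, and every unirational parametrization of it has degree divisible by $m$. The case of lowest degree is the double cover of $\PP^N\times\PP^N\times\PP^N$ branched along a divisor of tridegree $(2,2,2)$. This is a Fano variety of dimension $3N$ and index $N$ with three quadric fibrations. The theorem says that the very general one is stably irrational for every $N$.

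The dimensions of the factors need not be equal, but some restriction on them is necessary. For double covers of $\PP^n\times(\PP^N)^r$ branched in multidegree $(2,\ldots,2)$, with $r\geq 2$ fixed and $N\to\infty$, we show that the largest $n$ for which the very general cover is stably irrational is asymptotic to $(N^2/2)^r$; see Theorem \ref{thm:unequal} and Remark \ref{rem:sharp}.

With two factors our answer is incomplete. For $N\geq 3$, Theorem \ref{thm:two} treats all cyclic covers of $\PP^N\times\PP^N$ with ample branch divisor, except those for which $m$ is prime and $L=\mathcal{O}(1,1)$. We do not settle this last series, which contains the double covers of Verra type.

\medskip

Our proof belongs to the specialization method of \cite{Voi,CTP1}, in the form developed by Schreieder \cite{Sch1,Sch2}. From Schreieder we take the use of a symbol of top degree on a torus, its vanishing on Fermat--Pfister forms, and the use of a transcendental parameter to show that it is nonzero. From \cite{BBPZ} we take the idea of rescaling the normal coordinates along a nonlinear subvariety.

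The new ingredient is the affine hypersurface
\[
w^m=\sum_{I}t^Iu_I^m+\sum_{i=1}^d\bigl(t_i+t_i^{1-m}\bigr)+s,
\]
where the $t^I$ are distinct squarefree monomials of degree at least two. The middle sum forces the symbol $\{t_1,\ldots,t_d\}$ to vanish at infinity. Each of its terms involves a single variable, so its degree does not grow with $d$. The negative powers are produced by bilinear relations $xy=1$ between two factors of $Y$, and a third factor supplies the coefficient $t^I$ attached to each relation. Because the symbol vanishes in every completion at infinity, the argument needs neither resolutions nor alterations.

\medskip

Section \ref{sec:prelim} recalls the facts we use about torsion orders and Milnor K-theory. Section \ref{sec:ref} studies the hypersurfaces above and proves the specialization criterion, Theorem \ref{thm:spec}. In Section \ref{sec:covers} we construct degenerations of cyclic covers and prove the results stated in this introduction.

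\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
The field $k$ and the integer $m$ are as in the introduction. The letter $e$ always denotes a divisor of $m$ with $e\geq 2$. We put $R=k[[\tau]]$ and $K=k((\tau))$. Varieties are integral. We write $[d]=\{1,\ldots,d\}$, and $t^I=\prod_{i\in I}t_i$ for $I\subset[d]$.

Let $Y$ be a smooth projective $k$-variety of positive dimension and let $L$ be a very ample line bundle on $Y$. An \emph{$m$-fold cyclic cover of $(Y,L)$} is the subscheme $w^m=F$ of the total space of $L$, where $F$ is a section of $L^m$ with smooth zero divisor. It is smooth, projective and connected.

\subsection{The torsion order}\label{ss:tor}
Let $X$ be a smooth projective variety over an algebraically closed field $\Omega$. For a field extension $E$ of $\Omega$, let $A_0(X_E)\subset\CH_0(X_E)$ be the subgroup of classes of degree zero. The \emph{torsion order} $\Tor(X)$ is the least positive integer that kills $A_0(X_E)$ for every $E$. It is $\infty$ if there is no such integer, and we agree that every positive integer divides $\infty$. The following facts are standard; see \cite[\S1, \S3]{CL} and \cite{Sch2}.

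\begin{prop}\label{prop:tor}
\leavevmode
\begin{enumerate}
\item The torsion order does not change under extensions of the algebraically closed base field.
\item It equals $1$ if $X$ is retract rational, in particular if $X$ is stably rational. It divides the degree of every generically finite dominant rational map from a projective space to $X$.
\item Suppose that $\Tor(X)$ is finite, that $\Omega$ is an algebraic closure of a field $F$, and that $X=X'_\Omega$ for an $F$-variety $X'$. Then there is a finite extension $F'$ of $F$ such that $\Tor(X)$ kills $A_0(X'_E)$ for every field $E\supset F'$.
\item In a smooth projective family with geometrically connected fibers over a variety, the torsion order of every geometric fiber divides that of the geometric generic fiber.
\end{enumerate}
\end{prop}

In (3), one takes for $F'$ a field over which a decomposition of $\Tor(X)$ times the diagonal is defined.

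\begin{cor}\label{cor:verygeneral}
Suppose that, over some algebraically closed extension of $k$, there is an $m$-fold cyclic cover of $(Y,L)$ whose torsion order is divisible by $e$. Then the torsion order of a very general $m$-fold cyclic cover of $(Y,L)$ over $k$ is divisible by $e$.
\end{cor}

\begin{proof}
The pair $(Y,L)$ is defined over a countable algebraically closed subfield $k_0$ of $k$. Let $B$ be the $k_0$-variety of sections of $L^m$ with smooth zero divisor. By Proposition \ref{prop:tor}(4), the geometric generic cover over $B$ has torsion order divisible by $e$. A very general point of $B(k)$ lies over the generic point of $B$, so Proposition \ref{prop:tor}(1) gives the result.
\end{proof}

\subsection{Milnor K-theory}
For a field $E\supset k$, we write $\KM_j(E)$ for its Milnor K-groups. We work in $\KM_j(E)/e$, where every symbol with an entry in $k^\times$ is zero. A discrete valuation $v$ on $E$ has a residue map $\partial_v$. It factors through the K-groups of the completion, and it satisfies
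\[
\partial_v\{g,t_1,\ldots,t_d\}=v(g)\{\bar t_1,\ldots,\bar t_d\}
\]
when the $t_i$ are units. A finite extension $E'/E$ has a norm map $\Nm_{E'/E}$, whose composition with restriction is multiplication by $[E':E]$. If $C$ is a regular proper integral curve over $E$ and $\beta\in\KM_{d+1}(E(C))$, then the reciprocity law \cite[2.2]{Ros} states that
\begin{equation}\label{eq:reciprocity}
\sum_{y}\Nm_{E(y)/E}\,\partial_y(\beta)=0,
\end{equation}
where $y$ runs over the closed points of $C$.

The next lemma is Schreieder's relation for Fermat--Pfister forms \cite{Sch2}. We include its short proof.

\begin{lemma}\label{lem:pfister}
Let $E\supset k$ be a field, let $t_1,\ldots,t_d\in E^\times$, and put $\alpha=\{t_1,\ldots,t_d\}\in\KM_d(E)/e$. Let $c_I$, for $I\subset[d]$, be elements of $E$ that are not all zero, and put $P=\sum_I t^Ic_I^e$. If $P\neq 0$, then $\alpha\cdot\{P\}=0$. If $P=0$, then $\alpha=0$.
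\end{lemma}

\begin{proof}
For $d=0$, the element $P$ is a nonzero $e$-th power and the statement is clear. Let $d\geq 1$. Put $\beta=\{t_1,\ldots,t_{d-1}\}$ and write $P=A+t_dB$, where $A$ and $B$ are expressions of the same kind in $t_1,\ldots,t_{d-1}$. We may assume that $\beta\neq 0$. By induction, $A$ vanishes only if all the $c_I$ that occur in it vanish, and otherwise $\beta\cdot\{A\}=0$. The same holds for $B$.

If $B=0$, then $P=A\neq 0$ and $\alpha\cdot\{P\}=0$. If $A=0$, then $P=t_dB\neq 0$, and $\alpha\cdot\{P\}=0$ because $\{t_d,t_d\}=\{t_d,-1\}=0$. In the remaining case put $u=-t_dB/A$. Then $\alpha=\beta\cdot\{u\}$ and $P=A(1-u)$. If $P=0$, then $u=1$ and $\alpha=0$. If $P\neq 0$, then $\alpha\cdot\{P\}=\beta\cdot\{u,1-u\}=0$.
\end{proof}

\section{Reference hypersurfaces and specialization}\label{sec:ref}

In this section we construct an invariant of zero-cycles on any compactification of certain affine hypersurfaces. We then use it to bound the torsion order of varieties that degenerate to them.

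\subsection{The reference hypersurfaces}

\begin{definition}\label{def:ref}
Let $d\geq 1$. Let $\cI$ be a set of subsets of $[d]$, each of cardinality at least two, and let $s\in k$ be transcendental over the prime field. The \emph{reference hypersurface of exponent $e$} attached to these data is the closed subscheme $Z$ of $\Gm^d\times\A^{\cI}\times\A^1$, with coordinates $(t_i)$, $(u_I)$ and $w$, defined by
\begin{equation}\label{eq:ref}
w^m=\sum_{I\in\cI}t^Iu_I^e+\sum_{i=1}^d\bigl(t_i+t_i^{1-e}\bigr)+s.
\end{equation}
For a field $E\supset k$ and a point $P=(t,u,w)$ of $Z(E)$, we put
\[
\alpha(P)=\{t_1,\ldots,t_d\}\in\KM_d(E)/e.
\]
\end{definition}

The scheme $Z$ is smooth over $k$ wherever $w\neq 0$. We abbreviate $\theta_i=t_i+t_i^{1-e}$.

\begin{lemma}\label{lem:infinity}
Let $E\supset k$ be a field that is complete for a discrete valuation $v$ trivial on $k$, and let $\mathcal{O}$ be its valuation ring. If $P\in Z(E)$ does not lie in $Z(\mathcal{O})$, then $\alpha(P)=0$.
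\end{lemma}

\begin{proof}
By Hensel's lemma, $1+x$ is an $e$-th power whenever $v(x)>0$. Let $J$ be the set of indices $i$ with $v(t_i)\neq 0$. We have
\[
\theta_i=t_i\,(1+t_i^{-e})=t_i\cdot t_i^{-e}(1+t_i^{e}).
\]
Use the first expression if $v(t_i)<0$ and the second if $v(t_i)>0$. This shows that, for $i\in J$, the element $\theta_i$ has negative valuation and is $t_i$ times an $e$-th power.

Equation \eqref{eq:ref} can be written as
\[
-w^m+\sum_{I\in\cI}t^Iu_I^e+\sum_{i\in J}\theta_i+\rho=0,
\qquad \rho=s+\sum_{i\notin J}\theta_i\in\mathcal{O}.
\]
Each term other than $\rho$ has the form $t^Ic_I^e$. The corresponding sets $I$ are the empty set, the members of $\cI$, and the singletons in $J$. They are pairwise distinct.

At least one of these terms, say $T$, has negative valuation. This was shown above if $J\neq\emptyset$. If $J=\emptyset$, it holds because $w$ or some $u_I$ is not in $\mathcal{O}$. Now $T+\rho=T(1+\rho/T)$ is $T$ times a nonzero $e$-th power. Absorbing $\rho$ into $T$ therefore gives a relation $\sum_It^Ic_I^e=0$ in which not all $c_I$ vanish. By Lemma \ref{lem:pfister}, $\alpha(P)=0$.
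\end{proof}

\begin{lemma}\label{lem:nonzero}
There are a field $E\supset k$ and a point $P\in Z(E)$ with $w\neq 0$ such that $\alpha(P)$ has order $e$. There is also a point $P_0\in Z(k)$ with $w\neq 0$.
\end{lemma}

\begin{proof}
Since $s$ is transcendental, there is a valuation $v_0\colon k^\times\to\Gamma$ that is trivial on the prime field and satisfies $v_0(s)<0$. Order $\Gamma\times\Z^d$ lexicographically, with $\Gamma$ first. Define a valuation $v$ on the rational function field $k(t_1,\ldots,t_d)$ by setting
\[
v\Bigl(\sum_a c_at_1^{a_1}\cdots t_d^{a_d}\Bigr)=\min_{c_a\neq 0}\,(v_0(c_a),a)
\]
for nonzero polynomials. Let $E$ be the henselization, which has the same value group. We have $v(\theta_i/s)>0$ for all $i$, and $m$ is invertible in the residue field. Hence $s+\sum_i\theta_i=w^m$ for some $w\in E^\times$. Put $P=(t,0,w)$.

Let $\lambda\colon E^\times\to\Z^d$ be the second component of $v$. For $x\neq 0,1$, either $v(x)=0$, or $v(1-x)=0$, or $v(x)=v(1-x)$. In each case $\lambda(x)\wedge\lambda(1-x)=0$. So $\lambda$ induces a homomorphism $\KM_d(E)\to\bigwedge^d\Z^d=\Z$, and it sends $\{t_1,\ldots,t_d\}$ to $1$. It follows that $\alpha(P)$ has order $e$.

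For $P_0$, take $t_i=1$, $u_I=0$ and $w^m=2d+s$.
\end{proof}

\subsection{An invariant of zero-cycles}
The following homomorphism is a variant of Merkurjev's pairing between zero-cycles and unramified classes \cite{Mer}. Lemma \ref{lem:infinity} allows us to extend it by zero over an arbitrary boundary.

\begin{prop}\label{prop:pairing}
Let $\overline{Z}$ be a proper $k$-scheme that contains a reference hypersurface $Z$ of exponent $e$ as an open subscheme, and let $E\supset k$ be a field. Then there is a homomorphism
\[
\varphi\colon\CH_0(\overline{Z}_E)\to\KM_d(E)/e
\]
that sends a closed point $x$ to $\Nm_{E(x)/E}\,\alpha(x)$ if $x\in Z_E$, and to $0$ otherwise.
\end{prop}

\begin{proof}
The formula defines $\varphi$ on zero-cycles. Let $C\subset\overline{Z}_E$ be a closed integral curve and let $g\in E(C)^\times$. We must show that $\varphi(\mathrm{div}\,g)=0$. This is clear if $C$ does not meet $Z_E$. Otherwise the generic point of $C$ is a point $\eta\in Z(E(C))$. Let $\nu\colon C'\to C$ be the normalization, and put $\beta=\{g\}\cdot\alpha(\eta)$. Consider a closed point $y$ of $C'$, with image $x=\nu(y)$.

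If $x\in Z_E$, then the $t_i$ are units at $y$, and
\[
\Nm_{E(y)/E}\,\partial_y(\beta)=\mathrm{ord}_y(g)\,[E(y):E(x)]\,\varphi(x).
\]
If $x\notin Z_E$, then $\eta$ does not extend to a point of $Z$ over the completed local ring of $C'$ at $y$, because $\overline{Z}$ is separated. By Lemma \ref{lem:infinity}, $\alpha(\eta)$ vanishes over the completion of $E(C)$ at $y$. Thus $\partial_y(\beta)=0$, and the displayed equality holds again, with both sides equal to zero.

Now sum over $y$. The right hand sides add up to $\varphi(\mathrm{div}\,g)$, and the left hand sides add up to zero by \eqref{eq:reciprocity}.
\end{proof}

\subsection{The specialization criterion}

\begin{theorem}\label{thm:spec}
Let $X$ be a smooth, projective and geometrically connected $K$-scheme. Suppose that there is a flat affine $R$-scheme $\cU$ of finite type such that $\cU_K$ is isomorphic to an open subscheme of $X$ and $\cU_k$ is isomorphic to a reference hypersurface $Z$ of exponent $e$. Then $e$ divides $\Tor(X_{\overline{K}})$.
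\end{theorem}

\begin{proof}
We may assume that $q=\Tor(X_{\overline{K}})$ is finite. A finite extension of $K$ is again a field of Laurent series over $k$, and the hypothesis is preserved by base change to its valuation ring. By Proposition \ref{prop:tor}(3), we may therefore assume that $q$ kills $A_0(X_{K'})$ for every field $K'\supset K$.

Glue $X$ and $\cU$ along $\cU_K$. The resulting $R$-scheme is of finite type. It is separated, because $\cU_K\to X\times_R\cU=X\times_K\cU_K$ is the graph of a morphism to $X$ and hence a closed immersion. By Nagata's compactification theorem, it is an open subscheme of a proper $R$-scheme $\cX$. The special fiber $\overline{Z}=\cX_k$ contains $Z$ as an open subscheme.

Take $E$, $P$ and $P_0$ as in Lemma \ref{lem:nonzero}. Since $\cU$ is flat over $R$ and $Z$ is smooth at $P$ and $P_0$, the scheme $\cU$ is smooth over $R$ at these points. They therefore lift to points of $\cU$ over $E[[\tau]]$. The generic fibers of these lifts are points $\widetilde{P}$ and $\widetilde{P}_0$ of $X$ over $E((\tau))$, and $q(\widetilde{P}-\widetilde{P}_0)$ is rationally equivalent to zero.

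Push this relation forward along the proper morphism $X\to\cX_K$, and apply Fulton's specialization map \cite[\S20.3]{Ful} for $\cX\times_RE[[\tau]]$. We obtain $q(P-P_0)=0$ in $\CH_0(\overline{Z}_E)$. Since $\alpha(P_0)=0$, Proposition \ref{prop:pairing} gives $q\,\alpha(P)=0$. As $\alpha(P)$ has order $e$, it follows that $e$ divides $q$.
\end{proof}

\section{Applications to cyclic covers}\label{sec:covers}

\subsection{Degenerations of cyclic covers}
Let $Y$ be a smooth projective $k$-variety of dimension $n\geq 1$, with a very ample line bundle $L$.

\begin{definition}
A \emph{chart} of $(Y,L)$ consists of an affine open subscheme $V\subset Y$, a nowhere vanishing section $\sigma$ of $L|_V$, and an \'etale morphism $x=(x_1,\ldots,x_n)\colon V\to\A^n$ whose fiber over the origin is a single point. A polynomial in $k[x_1,\ldots,x_n]$ is \emph{allowed} if $\mu\sigma^m$ extends to a global section of $L^m$ for every monomial $\mu$ that occurs in it.
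\end{definition}

\begin{prop}\label{prop:degeneration}
Fix a chart of $(Y,L)$. Let $t_1,\ldots,t_d$ be some of the coordinates $x_i$, and let $a_1,\ldots,a_c,b_1,\ldots,b_c,g$ be polynomials in $k[x_1,\ldots,x_n]$. Assume the following.
\begin{enumerate}
\item The functions $(t,b)$ define an isomorphism from the open subscheme $\{t_1\cdots t_d\neq 0\}$ of $\A^n$ onto $T=\Gm^d\times\A^c$.
\item The polynomials $g$ and $a_jb_j^e$, for $1\leq j\leq c$, are allowed.
\item Let $\bar a_j$ and $\bar g$ be the restrictions of $a_j$ and $g$ to $\Gm^d\times\{0\}\subset T$. Then the hypersurface
\[
w^m=\sum_{j=1}^c\bar a_j(t)\,u_j^e+\bar g(t)
\]
in $T\times\A^1$ is isomorphic to a reference hypersurface of exponent $e$.
\end{enumerate}
Then the torsion order of a very general $m$-fold cyclic cover of $(Y,L)$ is divisible by $e$.
\end{prop}

\begin{proof}
Put
\[
F=g+\tau^{-e}\sum_{j=1}^ca_jb_j^e\in K[x_1,\ldots,x_n].
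\]
By (2), $F(x/\tau)\sigma^m$ is a global section of $L^m$ on $Y_K$. By Bertini's theorem there is a global section of $L^m$ over $k$ with smooth zero divisor. We write it as $G\sigma^m$, with $G$ regular on $V$. Smoothness is an open condition in a pencil, so there is an integer $h\geq 1$ such that
\[
\bigl(F(x/\tau)+\tau^hG\bigr)\sigma^m
\]
has smooth zero divisor. Let $X$ be the corresponding cyclic cover of $Y_K$.

Let $\iota\colon T\to\A^n$ be the open immersion inverse to $(t,b)$, and consider
\[
\psi\colon T_R\to\A^n_R,\qquad (t,u)\mapsto\tau\cdot\iota(t,\tau u).
\]
This morphism is an open immersion over $K$, and it maps the special fiber to the origin. Let $\cT$ be the fiber product of $\psi$ and $x\colon V_R\to\A^n_R$. It is affine and \'etale over $T_R$. Its generic fiber is open in $V_K$, and its special fiber is $T$.

On $\cT_K$ we have $x/\tau=\iota(t,\tau u)$, and hence $b_j(x/\tau)=\tau u_j$. So $F(x/\tau)+\tau^hG$ extends to the regular function
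\[
\Phi=\sum_{j=1}^ca_j(\iota(t,\tau u))\,u_j^e+g(\iota(t,\tau u))+\tau^hG
\]
on $\cT$. Let $\cU$ be the finite flat cover of $\cT$ defined by $w^m=\Phi$. Then $\cU$ is flat over $R$, its generic fiber is open in $X$, and its special fiber is the hypersurface in (3). The result now follows from Theorem \ref{thm:spec} and Corollary \ref{cor:verygeneral}.
\end{proof}

\begin{remark}\label{rem:check}
Condition (3) holds in the following situation. Suppose that $\bar g=s+\sum_i(t_i+t_i^{1-e})$, with $s$ transcendental over the prime field. Suppose also that each $\bar a_j$ is the product of $t^{I_j}$ and the $e$-th power of a Laurent monomial, where $I_1,\ldots,I_c$ are distinct subsets of $[d]$ of cardinality at least two. Multiplying each $u_j$ by a Laurent monomial then gives equation \eqref{eq:ref}. We call $t^{I_j}$ the \emph{class} of $a_j$.
\end{remark}

We will apply Proposition \ref{prop:degeneration} to products $Y=Y_1\times\cdots\times Y_r$ with $L=H_1^{\ell_1}\boxtimes\cdots\boxtimes H_r^{\ell_r}$, where the $H_i$ are very ample and $\ell_i\geq 1$. Choose a point $p_i$ of $Y_i$ and a section $\sigma_i$ of $H_i$ that does not vanish at $p_i$. Choose $\dim Y_i$ further sections whose ratios with $\sigma_i$ form a system of local parameters at $p_i$. We call these ratios the \emph{coordinates of the $i$-th factor}. Together with $\sigma=\prod_i\sigma_i^{\ell_i}$, they define a chart on a small affine neighborhood of $(p_1,\ldots,p_r)$. A polynomial is allowed in this chart if, for every $i$, it has degree at most $m\ell_i$ in the coordinates of the $i$-th factor.

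From now on we use this chart, and we fix an element $s\in k$ that is transcendental over the prime field.

\subsection{Products of at least three factors}

\begin{theorem}\label{thm:main}
Let $r\geq 3$. Let $Y_1,\ldots,Y_r$ be smooth projective $k$-varieties of the same dimension $N\geq 1$, and let $H_i$ be a very ample line bundle on $Y_i$. Then the torsion order of a very general $m$-fold cyclic cover of $(Y_1\times\cdots\times Y_r,\,H_1\boxtimes\cdots\boxtimes H_r)$ is divisible by $m$.
\end{theorem}

\begin{proof}
We apply Proposition \ref{prop:degeneration} with $e=m$. Indices of factors are read modulo $r$.

\smallskip\noindent
\emph{Case 1: $N=2l$ is even.} Denote the coordinates of the $i$-th factor by $x_{i,j}$ and $y_{i,j}$, for $1\leq j\leq l$. We take all the $x_{i,j}$ as the coordinates $t$, and we put
\begin{equation}\label{eq:even}
\begin{gathered}
b_{i,j}=x_{i,j}\,y_{i+1,j}-1,\qquad a_{i,j}=x_{i+2,j}\,y_{i+2,j}^{m-1},\\
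g=s+\sum_{i,j}\bigl(x_{i,j}+y_{i+1,j}^{m-1}\bigr).
\end{gathered}
\end{equation}
Condition (1) holds because $y_{i+1,j}=(1+b_{i,j})/x_{i,j}$. Since $r\geq 3$, the factors $i$, $i+1$ and $i+2$ are distinct. The polynomial $a_{i,j}b_{i,j}^m$ has degree $m$ in each of them and does not involve the others, and $g$ has degree less than $m$. This gives (2).

On the locus $b=0$ we have $y_{i+1,j}=x_{i,j}^{-1}$. So $\bar g$ has the form required in Remark \ref{rem:check}, and
\[
\bar a_{i,j}=x_{i+1,j}\,x_{i+2,j}\cdot x_{i+1,j}^{-m}.
\]
The classes $x_{i+1,j}x_{i+2,j}$ are distinct, again because $r\geq 3$. This gives (3).

\smallskip\noindent
\emph{Case 2: $N=2l+1$ with $l\geq 1$.} The $i$-th factor has one further coordinate $z_i$, for $1\leq i\leq r$. We keep the data \eqref{eq:even}, we add $z_1$ to the coordinates $t$, and we add $z_1+z_r^{m-1}$ to $g$. Put $\tilde z_i=z_i$ for $1\leq i<r$, and $\tilde z_r=z_r^{m-1}$. We add the following $r-1$ pairs of polynomials:
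\begin{align*}
b'_i&=z_{i+1}-z_i, & a'_i&=x_{i+2,1}\,\tilde z_{i+2}\qquad(1\leq i\leq r-2),\\
b'_r&=z_rz_1-1, & a'_r&=x_{2,1}\,\tilde z_2.
\end{align*}
Where $z_1\neq 0$, one can solve for $z_2,\ldots,z_r$ in terms of $z_1$ and the $b'_i$, so (1) holds. Each $b'_i$ has degree one in the factors $i$ and $i+1$, while $a'_i$ has degree at most $m$ in the factor $i+2$. This gives (2).

On the locus $b=b'=0$ we have $z_1=\cdots=z_{r-1}=z_r^{-1}$. So $\bar g$ has the required form, and the new classes are $x_{i,1}z_1$ for $2\leq i\leq r$. They differ from each other and from the classes in Case 1. This gives (3).

\smallskip\noindent
\emph{Case 3: $N=1$.} Denote the coordinates of the factors by $x,x',z_3,\ldots,z_r$. We take $x,z_3,\ldots,z_r$ as the coordinates on $\Gm^d$, so that $d=r-1\geq 2$. We put $c=1$ and
\[
b=x'-x,\qquad a=\pi^{m-1},\qquad\text{where }\pi=z_3\cdots z_r.
\]
Condition (1) is clear. The characters
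\[
\chi_1=x,\qquad \chi_2=z_3/x,\qquad \chi_i=z_{i+1}\quad(3\leq i\leq d)
\]
form another system of coordinates on $\Gm^d$, and their product is $\pi$. Let $f=s+\sum_i(\chi_i+\chi_i^{1-m})$. In each monomial of $ax^mf$, the exponent of $x$ lies between $1$ and $2m-1$, and the exponent of each $z_i$ lies between $0$ and $m$. Let $g$ be the polynomial obtained from $ax^mf$ by replacing $x^j$ with $x^m(x')^{j-m}$ whenever $j>m$. Then (2) holds, and $\bar g=ax^mf$.

The hypersurface in (3) is $w^m=\pi^{m-1}(u^m+x^mf)$. Choose $\zeta\in k$ with $\zeta^m=-1$, and put $w'=\zeta u/x$ and $u'=\zeta w/(\pi x)$. The equation becomes
\[
(w')^m=\chi_1\cdots\chi_d\,(u')^m+f.
\]
This is the reference hypersurface with $\cI=\{[d]\}$.
\end{proof}

\begin{cor}
Let $N\geq 1$ and $r\geq 3$, and let $L$ be any ample line bundle on $(\PP^N)^r$. Then a very general $m$-fold cyclic cover of $((\PP^N)^r,L)$ is neither stably rational nor retract rational.
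\end{cor}

\begin{proof}
The bundle $L$ is an exterior product of very ample line bundles. Apply Theorem \ref{thm:main} and Proposition \ref{prop:tor}(2).
\end{proof}

\subsection{Further applications}
We first consider two factors.

\begin{theorem}\label{thm:two}
Let $Y_1$ and $Y_2$ be smooth projective $k$-varieties of dimension $N\geq 3$, with very ample line bundles $H_1$ and $H_2$, and let $\ell\geq 1$. Let $X$ be a very general $m$-fold cyclic cover of $(Y_1\times Y_2,\,H_1^{\ell}\boxtimes H_2)$. If $\ell\geq 2$, then $\Tor(X)$ is divisible by $m$. If $\ell=1$, then $\Tor(X)$ is divisible by every proper divisor of $m$.
\end{theorem}

\begin{proof}
Let $e=m$ if $\ell\geq 2$, and let $e\geq 2$ be a proper divisor of $m$ if $\ell=1$. In both cases $e+2\leq m\ell$. Denote the coordinates of the two factors by $x_j$ and $y_j$, with $j\in\Z/N$. We take the $x_j$ as the coordinates $t$, and we put
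\[
b_j=x_jy_j-1,\qquad a_j=x_jx_{j+1},\qquad g=s+\sum_j\bigl(x_j+y_j^{e-1}\bigr).
\]
The polynomial $a_jb_j^e$ has bidegree $(e+2,e)$, so it is allowed, as is $g$. The classes $x_jx_{j+1}$ are distinct because $N\geq 3$. Hence Proposition \ref{prop:degeneration} and Remark \ref{rem:check} apply.
\end{proof}

\begin{remark}
If $\ell=1$ and $m$ is prime, the theorem gives nothing. In that case $e=m$, and $b_j^m$ already has the largest allowed bidegree. Its coefficient $a_j$ would have to be constant, so that it would have the same class as $w^m$, and the proof of Lemma \ref{lem:infinity} would no longer apply.
\end{remark}

Finally, we allow factors of different dimensions.

\begin{theorem}\label{thm:unequal}
Let $Y$ be a product of smooth projective $k$-varieties, and let $L$ be an exterior product of very ample line bundles on the factors. The torsion order of a very general $m$-fold cyclic cover of $(Y,L)$ is divisible by $m$ in each of the following cases.
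\begin{enumerate}
\item For some $l\geq 2$, three of the factors have dimension at least $2l$, and
\[
\dim Y\leq 6l+\binom{l}{2}^2.
\]
\item The product consists of $r\geq 2$ factors of dimension $N\geq 3$ and one further factor of dimension $n$, where
\[
rN\leq n\leq M-rN-1,\qquad M=\Bigl(\sum_{i=0}^{m}\binom{N}{i}\Bigr)^r.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We apply Proposition \ref{prop:degeneration} and Remark \ref{rem:check} with $e=m$.

(1) Choose $2l$ coordinates in each of the three large factors, and use on them the data \eqref{eq:even} with $r=3$. At most $\binom{l}{2}^2$ coordinates remain. To each remaining coordinate $v$ we can therefore assign a different ordered pair $(\{j,j'\},\{h,h'\})$ of two-element subsets of $[l]$. Choose two of the three large factors, $i<i'$, that do not contain $v$, and put
\[
b_v=v,\qquad a_v=x_{i,j}\,x_{i,j'}\,x_{i',h}\,x_{i',h'}.
\]
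The polynomials $a_vb_v^m$ are allowed. The classes $a_v$ are distinct and have degree four, so they also differ from the classes coming from \eqref{eq:even}.

(2) Denote the coordinates of the first $r$ factors by $x_{i,j}$, with $i\in\Z/r$ and $j\in\Z/N$, and take them as the coordinates $t$. Denote $rN$ of the coordinates of the last factor by $y_{i,j}$. Put
\[
b_{i,j}=x_{i,j}y_{i,j}-1,\qquad a_{i,j}=x_{i+1,j}\,x_{i+1,j+1},\qquad
g=s+\sum_{i,j}\bigl(x_{i,j}+y_{i,j}^{m-1}\bigr).
\]
The polynomials $a_{i,j}b_{i,j}^m$ are allowed because $r\geq 2$, and the $a_{i,j}$ are distinct because $N\geq 3$.

There are $M$ squarefree monomials in the $x_{i,j}$ that have degree at most $m$ in each factor. After removing $1$, the $x_{i,j}$ and the $a_{i,j}$, we are left with $M-1-2rN\geq n-rN$ of them. For each of the $n-rN$ remaining coordinates $v$ of the last factor, put $b_v=v$ and let $a_v$ be a different one of these monomials. Then $a_vb_v^m$ is allowed, and all the classes are distinct and of degree at least two.
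\end{proof}

\begin{remark}\label{rem:sharp}
For $m=2$, the upper bound in Theorem \ref{thm:unequal}(2) is asymptotically sharp. Let $X$ be a general double cover $w^2=F$ of $\PP^n\times(\PP^N)^r$, where $F$ has multidegree $(2,\ldots,2)$. Expand $F$ in the monomials on $(\PP^N)^r$. The coefficients are $\binom{N+2}{2}^r$ quadratic forms on $\PP^n$, and they have a common zero if $n\geq\binom{N+2}{2}^r$. Together with $w=0$, such a zero is a rational point of the generic fiber of $X\to(\PP^N)^r$. This fiber is a smooth quadric, so $X$ is rational.

On the other hand, for $r\geq 2$ and $N\geq 3$, a very general $X$ is not retract rational when
\[
rN\leq n\leq\Bigl(\binom{N+1}{2}+1\Bigr)^r-rN-1.
\]
For fixed $r$ and $N\to\infty$, both this upper bound and $\binom{N+2}{2}^r$ are asymptotic to $(N^2/2)^r$.
\end{remark}

\end{document}
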